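# Farthest insertion has a constant approximation ratio in Euclidean space, but not in metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether the farthest insertion heuristic for the traveling salesman problem has a constant approximation ratio has been open since the work of Rosenkrantz, Stearns and Lewis in 1977. We settle both the Euclidean and the metric form of the question. In Euclidean space the ratio is bounded by an absolute constant, independent of the dimension. In metric spaces with $n$ points it can be $\Omega(\log n/\log\log n)$, for every starting city and every tie-breaking rule. The upper bound uses the multiscale analysis of almost flat arcs developed by Schul and by Badger and McCurdy for the Analyst's Traveling Salesman Theorem.

## 1. Introduction

Let $(V,d)$ be a finite metric space of *cities*, and let $\mathrm{OPT}(V)$ be the length of a shortest tour. The *excess* of an ordered triple is
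$$\partial(u,x,v)=d(u,x)+d(x,v)-d(u,v).$$
*Farthest insertion* starts from one city, regarded as a tour with a single loop, and repeats two steps.

1. Select a city $x$ whose distance $\delta(x)$ to the set of inserted cities is largest.
2. Choose an edge $uv$ of the current tour that minimizes $\partial(u,x,v)$, and replace it by $ux$ and $xv$.

A *run* is an execution with any first city and any resolution of ties. The minimum in step 2 is the *cost* $c(x)$, and the output tour has length $\sum_x c(x)$. Using an edge at the nearest inserted city shows that $c(x)\le 2\delta(x)$.

### Previous results

Rosenkrantz, Stearns and Lewis [RSL] proved that every insertion order gives ratio at most $\lceil\log_2 n\rceil+1$, and that nearest and cheapest insertion have ratio 2. Farthest insertion does better than those two rules in experiments, but its worst case was left open.

To my knowledge, $O(\log n)$ has remained the best upper bound, even in the plane. The best lower bounds have been the constants of Hurkens [H]: 6.5 for metric instances and 2.43 in the plane. Bafna, Kalyanasundaram and Pruhs [BKP] and Azar [A] showed that an adversarial insertion order can give ratio $\Omega(\log n/\log\log n)$ in the plane. Their orders are not farthest-first.

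Jones [J] and Schul [S] proved constant-factor bounds for a construction that Schul calls a local version of farthest insertion; see also [RV]. That construction builds a connected graph by rules that depend on local flatness. Its analysis does not cover the heuristic above, which maintains a cycle and may insert a city into an arbitrarily long edge.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every finite subset $V$ of a Euclidean space of any dimension, every run of farthest insertion produces a tour of length at most $C\cdot\mathrm{OPT}(V)$.

**Theorem 2.** There is an absolute constant $c>0$ such that, for every sufficiently large $n$, there is a metric space $V$ with at most $n$ points on which every run of farthest insertion produces a tour of length at least
$$c\,\frac{\log n}{\log\log n}\,\mathrm{OPT}(V).$$

The constant in Theorem 1 is very large and is not optimized. Theorem 2 matches the upper bound of [RSL] up to a factor $O(\log\log n)$. I do not close that gap.

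### Method

Badger and McCurdy [BM], following Okikiolu [O] and Schul [S], examine a curve in balls centered on nested nets and split it into arcs inside each ball. Bent arcs are paid for by telescoping the lengths of inscribed polygons. Balls containing several almost flat arcs are paid for by martingale weights on the curve. The result is a dimension-free bound on the total deviation from flatness.

Farthest insertion generates nested nets, and we apply this scheme to two curves at once. On the optimal tour, the estimate of [BM] pays for every insertion whose cost is explained by non-flatness of $V$. For each remaining insertion we examine a nearby arc of the *output* tour. That arc must fold back, contain a long edge, or turn by an amount much larger than the insertion cost. Telescoping shows that these insertions account for at most half of the output length.

For Theorem 2 we construct a metric on a cycle for which the heuristic maintains a tour that winds $K$ times around the cycle at every scale.

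## 2. Tools for the upper bound

In Sections 2 and 3, fix a run on a Euclidean set $V$ with at least three cities. Let $\Lambda$ be the length of its output, and put
$$A=2^{22}.$$

### 2.1 Nets and flatness

Set $\delta=\infty$ for the first city, and let $X_k=\{x:\delta(x)\ge 2^{-k}\}$ for $k\in\mathbb Z$. The values of $\delta$ do not increase during the run, so $X_k$ is an initial segment of the insertion order. Its points are at mutual distance at least $2^{-k}$, and every city is at distance less than $2^{-k}$ from $X_k$.

A city $x\in X_{k+1}\setminus X_k$ has *level* $k$. For such a city write
$$r=r(x)=2^{-k},\qquad R=A^2r,$$
and fix an *anchor* $a(x)\in X_k$ with $|x-a(x)|<r$. We have $c(x)<2r$, and every city inserted before $x$ is at distance at least $r/2$ from $x$.

For a set $E$ and a closed ball $Q$ meeting it, let
$$\beta_E(Q)=\inf_{\text{lines }L}\ \sup_{z\in E\cap Q}\frac{\operatorname{dist}(z,L)}{\operatorname{diam}Q}.$$
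The following is the only external result we use. It is due to Jones [J] in the plane and Okikiolu [O] in fixed dimension. Schul [S] identified the dimension-free form, and Badger and McCurdy completed its proof.

**Theorem A** ([BM, Theorem 1.3(ii) and Remark 1.4]). Let $E$ be a subset of a rectifiable curve $\Gamma$ in a Hilbert space. Let $(X_k)_{k\in\mathbb Z}$ be increasing, with each $X_k$ a maximal subset of $E$ whose mutual distances are at least $2^{-k}$. For every $b>1$,
$$\sum_{k}\sum_{x\in X_k}\beta_E\big(\overline B(x,b2^{-k})\big)^2\,2^{-k}\le C(b)\,\mathcal H^1(\Gamma),$$
where $C(b)$ depends only on $b$.

Let $h(x)$ be the least $h$ such that $V\cap\overline B(x,3R)$ lies within distance $h$ of a line through $x$. Fix such a line $L_x$. Translating a best approximating line so that it passes through $x$ gives
$$h(x)\le 12R\,\beta_V(\overline B(x,3R)).$$
Apply Theorem A with $E=V$, with $\Gamma$ an optimal polygon, and with $b=6A^2$. Since a city of level $k$ lies in $X_{k+1}$, we obtain
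$$\sum_x \frac{h(x)^2}{r(x)}\le C_0\,\mathrm{OPT}(V)\tag{1}$$
for an absolute constant $C_0$. Sums over cities omit the first city.

### 2.2 Three elementary inequalities

Let $y,z\ne u$. Put $b=|y-u|$ and $\ell=|z-u|$, and let $\hat y,\hat z$ be the unit vectors from $u$ toward $y,z$. Then
$$\partial(u,y,z)\ge \tfrac12 b\,|\hat y-\hat z|^2,\tag{2}$$
$$\partial(u,y,z)\le b\,|\hat y-\hat z|^2\qquad\text{if }\ell\ge 2b.\tag{3}$$
Inequality (2) follows from $|y-z|\ge\langle z-y,\hat z\rangle$. For (3), the identity $|y-z|^2=(\ell-b)^2+b\ell|\hat y-\hat z|^2$ gives
$$|y-z|\le \ell-b+\frac{b\ell}{2(\ell-b)}|\hat y-\hat z|^2.$$

Next let $\tau$ be a unit vector with $\langle y-u,\tau\rangle\ge0$. If the component of $y-u$ orthogonal to $\tau$ has norm at most $\eta$, then
$$|\hat y-\tau|^2\le 2\eta^2/b^2,\tag{4}$$
because $1-\cos\theta\le\sin^2\theta$ for $0\le\theta\le\pi/2$.

### 2.3 Packing lemmas for the output tour

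Parametrize the output polygon by a circle $\mathbb T$. Identify each city with the parameter at which the tour stops there. Distances and directions between points of $\mathbb T$ always refer to their images in Euclidean space.

Insertion preserves cyclic order. Hence the edges of any intermediate tour correspond to the arcs into which its cities cut $\mathbb T$.

An *arc* is a nonempty, connected, open, proper subset of $\mathbb T$. A *triple on an arc* consists of three points met in order when the arc is traversed in one of its two directions. Endpoints and repetitions are allowed. The *span* of the triple is the open subarc between its first and last points.

Given a finite list of triples, call a triple *free* if its span contains no point of an earlier triple. Then
$$\sum_{t\text{ free}}\partial(t)\le\Lambda.\tag{5}$$
To see this, add the triples in order to an inscribed polygon, adding the middle point of each triple last. The length never decreases and never exceeds $\Lambda$. Adding the middle point of a free triple increases it by the excess of that triple.

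In the next two lemmas there are finitely many arcs in total. An arc occurring at two levels is treated as two different members.

**Lemma 3 (folds).** Let $\alpha>0$. For each $k$, let $\mathcal I_k$ be a family of disjoint arcs, each carrying a triple of excess at least $\alpha2^{-k}$. Then
$$\sum_k\alpha2^{-k}|\mathcal I_k|\le4\Lambda.$$

*Proof.* Choose one such triple on each arc and give it weight $\alpha2^{-k}$. Process the triples in order of increasing $k$. Accept a triple if its span contains no point of a previously accepted one. By (5), the accepted triples have total weight at most $\Lambda$.

The span of a rejected triple contains a point of an accepted triple of strictly smaller level. Each point lies in at most one arc of each level. So an accepted triple of level $k'$ causes the rejection of weight at most $3\sum_{k>k'}\alpha2^{-k}=3\alpha2^{-k'}$. ∎

Let $e$ be an arc oriented from a city $u_e$ to a different city $v_e$. For $\rho>0$, let $w_e(\rho)$ be the first point of its closure at distance $\rho$ from $u_e$. If there is no such point, put $w_e(\rho)=v_e$. Let $n_e(\rho)$ be the unit vector from $u_e$ toward $w_e(\rho)$, and let $n_e(\infty)$ be the unit vector from $u_e$ toward $v_e$.

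**Lemma 4 (turning).** Let $\alpha>0$. For each $k$, let $\mathcal E_k$ be a family of disjoint oriented arcs, each containing no city of $X_k$ and having two distinct endpoints in $X_{k+1}$. For $e\in\mathcal E_k$, choose $\rho_e$ uniformly in $[\alpha2^{-k},2\alpha2^{-k}]$, all choices being independent. Then
$$\mathbb E\sum_e\rho_e\,|n_e(\rho_e)-n_e(\infty)|^2\le1200\,\Lambda.$$

*Proof.* Fix an integer $j\ge0$, put $\sigma_e=2^j\rho_e$, and consider the triples
$$t_e=\big(u_e,\ w_e(\sigma_e),\ w_e(2\sigma_e)\big).$$
We bound their total expected excess by random sampling, in the manner of Clarkson and Shor [CS].

Fix $e\in\mathcal E_k$ and condition on $\sigma_e$. The span of $t_e$ lies in $\overline B(u_e,2\sigma_e)$, so it has diameter at most $8\cdot2^j\alpha2^{-k}$.

Let $k'<k$. The endpoints of the arcs in $\mathcal E_{k'}$ belong to $X_k$, so none lies in $e$. Therefore $e$ meets at most one $e'\in\mathcal E_{k'}$. If a point of $t_{e'}$ lies in the span of $t_e$, then it is not an endpoint of $e'$. Its distance from $u_{e'}$ is thus exactly $\sigma_{e'}$ or $2\sigma_{e'}$.

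The distances from $u_{e'}$ to the span of $t_e$ lie in a fixed interval of length at most $8\cdot2^j\alpha2^{-k}$. The variable $\sigma_{e'}$ is uniform on an interval of length $2^j\alpha2^{-k'}$. So $t_{e'}$ has a point in the span of $t_e$ with probability at most $(8+4)2^{k'-k}$. Summing over $k'<k$, the expected number of triples of smaller level with a point in this span is at most 12. No other triple of level $k$ has a point there.

Mark each triple independently with probability $1/24$, and list the marked triples by increasing level. Conditionally on $\sigma_e$, the triple $t_e$ is marked and free with probability at least $\frac1{24}(1-\frac{12}{24})=\frac1{48}$. By (5),
$$\mathbb E\sum_e\partial(t_e)\le48\Lambda.$$

We also have $\sigma_e|n_e(\sigma_e)-n_e(2\sigma_e)|^2\le2\partial(t_e)$. This is (2) if the closed arc reaches distance $\sigma_e$ from $u_e$, and otherwise both sides vanish. Hence
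$$\mathbb E\sum_e\rho_e\,|n_e(2^j\rho_e)-n_e(2^{j+1}\rho_e)|^2\le96\cdot2^{-j}\Lambda.$$
For large $j$ we have $n_e(2^j\rho_e)=n_e(\infty)$. Summing over $j$ by Minkowski's inequality gives the bound $96(1-2^{-1/2})^{-2}\Lambda\le1200\Lambda$. ∎

## 3. Proof of Theorem 1

Call a city $x$ *expensive* if
$$\operatorname{diam}V>4R\qquad\text{and}\qquad c(x)>200\,h(x)^2/r.$$

The cities of level $k$ cost at most $2\cdot2^{-k}|X_{k+1}|\le4\,\mathrm{OPT}(V)$ in total, since $X_{k+1}$ is $2^{-k-1}$-separated. A nonempty level has $r\le2\operatorname{diam}V$, so at most 48 nonempty levels violate the first condition. By (1), the cities that are not expensive therefore cost at most
$$(192+200C_0)\,\mathrm{OPT}(V).\tag{6}$$
It remains to prove that the expensive cities cost at most $\Lambda/2$.

### 3.1 The arc of an expensive city

Let $x$ be expensive, of level $k$, and write $h=h(x)$. Since $c(x)<2r$, we have $h<r/10$. Let $\tau_x$ be a unit vector along $L_x$, and put $\pi_x(z)=\langle z-x,\tau_x\rangle$.

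Call a city *earlier* if it was inserted before $x$. Every earlier city $z\in\overline B(x,3R)$ satisfies $|\pi_x(z)|\ge r/2-h>0$. Choose the sign of $\tau_x$ so that $\pi_x(a(x))<0$.

**Lemma 5.** Let $U\subset\mathbb T$ be connected, contain $a(x)$, and have image in $\overline B(x,3R)$. Then $\pi_x(z)<0$ for every earlier city $z\in U$.

*Proof.* Otherwise there are earlier cities $u,v$, consecutive along $U$, with $\pi_x(u)<0<\pi_x(v)$. They form an edge of the tour at the time $x$ is inserted. For $z\in\{u,v\}$, Pythagoras' theorem gives
$$|z-x|-|\pi_x(z)|\le \frac{h^2}{|z-x|}\le\frac{2h^2}{r}.$$
Since $|u-v|\ge|\pi_x(u)|+|\pi_x(v)|$, we get $c(x)\le\partial(u,x,v)\le4h^2/r$. This contradicts the assumption that $x$ is expensive. ∎

Let $J(x)$ be the component of $\{t\in\mathbb T:|t-x|<R\}$ that contains $a(x)$. Since $\operatorname{diam}V>4R$, some city is farther than $2R$ from $x$. Hence some city of $X_k$ is farther than $R$ from $x$, and $J(x)$ is an arc.

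Extend each end of $J(x)$ to the first city of $X_k$ at or beyond that end, and call the resulting open arc $I(x)$. Thus
$$I(x)\cap X_k=J(x)\cap X_k.$$

It is essential that the constant in the next lemma does not depend on $A$.

**Lemma 6.** Each point of $\mathbb T$ lies in $I(x)$ for at most 40 expensive cities $x$ of any given level.

*Proof.* Fix $t\in\mathbb T$ and a level $k$. Let $Y$ be the set of expensive cities $x$ of level $k$ with $t\in J(x)$. We first show that $|Y|\le20$.

For $x,y\in Y$, the set $J(x)\cup J(y)$ is connected and has image in $\overline B(x,3R)$. The city $a(y)\in X_k$ was inserted before $x$, so Lemma 5 gives $\pi_x(a(y))<0$. Hence
$$\pi_x(y)<r.$$
Also $|x-y|<2R$, so $y$ is within distance $h(x)<r/10$ of $L_x$. If $|x-y|\ge2r$, it follows that $\pi_x(y)<0$, and that $y-x$ makes an angle of at most $\arcsin(1/20)$ with $-\tau_x$.

Three points of $Y$ at mutual distances at least $2r$ would therefore form a triangle with all angles at most $2\arcsin(1/20)<\pi/3$. This is impossible. So $Y$ is covered by at most two open balls of radius $2r$ centered in $Y$.

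In such a ball, with center $x$, the values of $\pi_x$ on $Y$ lie in $(-2r,r)$. They differ pairwise by more than $r/2-2r/10=0.3r$. Thus the ball contains at most 10 points of $Y$, and $|Y|\le20$.

Now suppose $t\in I(x)$. Travel within $I(x)$ from $t$ to $a(x)$. The first city of $X_k$ encountered, possibly $t$ itself, lies in $J(x)$. Given $t$, there are at most two possibilities for that city. The bound 40 follows. ∎

A finite family of arcs that covers each point at most 40 times splits into 80 families of disjoint arcs. Indeed, give separate colors to the at most 40 arcs through a fixed point. The other arcs are intervals on a line and can be colored greedily with 40 colors.

We may thus partition the expensive cities into 80 classes so that, within a class, the arcs $I(x)$ of each level are disjoint. Fix one class.

### 3.2 Three types of arcs

Divide the cities of the class into three types.

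* **Type 1.** The arc $I(x)$ carries a triple of excess at least $Ar$.
* **Type 2.** The city is not of type 1, and $J(x)$ meets the arc of an output edge of length greater than $R$.
* **Type 3.** All other cities of the class.

By Lemma 3 with $\alpha=A$, and since $c(x)<2r$, the cities of type 1 cost at most $8\Lambda/A$.

Charge each city $x$ of type 2 to an output edge $f$ as in the definition. The open arc of $f$ lies in $I(x)$, because the endpoints of $I(x)$ are cities. Hence $f$ is charged at most once per level, and only at levels with $A^22^{-k}<|f|$. Its total charge is at most $4|f|/A^2$. So the cities of type 2 cost at most $4\Lambda/A^2$.

For type 3, the arc $J(x)$ is almost flat. The next lemma shows that it points away from an edge that was available when $x$ was inserted.

**Lemma 7.** Let $x$ be of type 3. There is an edge of the tour at the time $x$ is inserted whose arc $e$, suitably oriented, lies in $I(x)$ and satisfies
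$$c(x)\le\frac{12}{A}\,\rho\,|n_e(\rho)-n_e(\infty)|^2\qquad\text{for all }\rho\in[R/2,R].$$

*Proof.* Write $a=a(x)$, $\pi=\pi_x$ and $\tau=\tau_x$. Every triple on $I(x)$ has excess less than $Ar$.

Every output edge whose arc meets $J(x)$ has length at most $R$, so its endpoints lie in $\overline B(x,2R)$. The closed $h$-neighborhood of $L_x$ is convex. It therefore contains the image of the closure of $J(x)$.

*The arc crosses the ball.* The endpoints $p,q$ of $J(x)$ are at distance $R$ from $x$, so $|\pi(p)|$ and $|\pi(q)|$ lie in $[R-h,R]$. If $\pi(p)$ and $\pi(q)$ had the same sign, then $|p-q|\le3h$ and
$$\partial(p,a,q)\ge2(R-r)-3h\ge Ar,$$
which is excluded. We may therefore assume that $\pi(q)\ge R-h$.

*The arc does not backtrack far.* Let $P$ be the closed subarc from $a$ to $q$ along $J(x)$. For $s\in P$,
$$Ar>\partial(a,s,q)\ge\big(\pi(a)-\pi(s)\big)+\big(\pi(q)-\pi(s)\big)-\big(\pi(q)-\pi(a)+2h\big).$$
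Since $\pi(a)>-r$, this gives
$$\pi(s)>-r-h-Ar/2>-(A-1)r\qquad(s\in P).\tag{7}$$

*Choice of the edge.* Let $u$ be the last earlier city on $P$, and let $v$ be the next earlier city on $\mathbb T$ in the same direction. There are at least two cities in $X_k$, so $v\ne u$. Let $e$ be the arc from $u$ to $v$. It contains no city of $X_k$, so $e\subset I(x)$.

Lemma 5 gives $\pi(u)<0$. Hence $u\neq q$, and $q\in e$. Put $b=|u-x|$. By (7) and the separation of earlier cities from $x$,
$$r/2\le b\le Ar,\qquad |u-q|\ge(R-h)+(r/2-h)>R.$$
Moreover,
$$Ar>\partial(u,q,v)\ge2\big(|u-q|-|u-v|\big),$$
so $|u-v|>R-Ar/2\ge2b$. Let $\hat x$ be the unit vector from $u$ toward $x$. The edge $uv$ was available to $x$, so (3) yields
$$c(x)\le b\,|\hat x-n_e(\infty)|^2.\tag{8}$$

*Comparison of directions.* Let $\rho\in[R/2,R]$ and $w=w_e(\rho)$. Since $|u-q|>R$, we have $w\in P$ and $|w-u|=\rho$. Thus $|\pi(w)-\pi(u)|\ge\rho-2h>Ar$. On the other hand, (7) and $\pi(u)<0$ give $\pi(w)-\pi(u)>-Ar$. Hence $\pi(w)>\pi(u)$.

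We can now apply (4) to both $x-u$ and $w-u$:
$$|\hat x-\tau|^2\le\frac{2h^2}{b^2},\qquad |n_e(\rho)-\tau|^2\le\frac{8h^2}{\rho^2}\le\frac{8h^2}{b^2}.$$
Together with (8), this gives
$$c(x)\le3b\left(\frac{10h^2}{b^2}+|n_e(\rho)-n_e(\infty)|^2\right)\le\frac{60h^2}{r}+3Ar\,|n_e(\rho)-n_e(\infty)|^2.$$
The first term on the right is less than $c(x)/2$, because $x$ is expensive. Finally, $6Ar\le12\rho/A$. ∎

The arcs supplied by Lemma 7 at level $k$ are disjoint, contain no city of $X_k$, and have endpoints in $X_{k+1}$. Lemma 4 with $\alpha=A^2/2$ shows that the cities of type 3 cost at most $14400\Lambda/A$.

Summing over the three types and the 80 classes, the expensive cities cost at most
$$80\left(\frac8A+\frac4{A^2}+\frac{14400}A\right)\Lambda\le\frac\Lambda2.$$
With (6), this gives $\Lambda\le(384+400C_0)\,\mathrm{OPT}(V)$. Theorem 1 is proved. ∎

## 4. Proof of Theorem 2

This section is independent of Sections 2 and 3. Fix an odd integer $K\ge3$ and put
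$$\varepsilon=\frac1{4K},\qquad\lambda=2-\varepsilon,\qquad\kappa_0=2\varepsilon,\qquad\kappa_i=\varepsilon\lambda^{i-1}\quad(i\ge1).$$
Since $1/2\le\lambda-1<1$, the partial sums
$$B_i=\kappa_0+\dots+\kappa_i=2\varepsilon+\varepsilon\,\frac{\lambda^i-1}{\lambda-1}$$
satisfy
$$\varepsilon\lambda^i<B_i\le2\varepsilon\lambda^i.\tag{9}$$

### 4.1 A subadditive function

For integers $t\ge0$ define
$$g(t)=\frac{1+2\varepsilon}{K}\,t-\sum_{i\ge0}\kappa_i\left\lfloor\frac{t}{K2^i}\right\rfloor.$$
The number
$$\left\lfloor\frac{s+t}{K2^i}\right\rfloor-\left\lfloor\frac{s}{K2^i}\right\rfloor-\left\lfloor\frac{t}{K2^i}\right\rfloor$$
is 0 or 1. When it is 1, say that the sum $s+t$ *carries at* $i$. Then
$$g(s)+g(t)-g(s+t)=\sum_{i:\ s+t\text{ carries at }i}\kappa_i.\tag{10}$$
In particular, $g$ is subadditive. We have $g(K)=1$, and the sum $K2^j+K2^j$ carries only at $j+1$. By induction,
$$g(K2^j)=\lambda^j.$$
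If $0\le s\le K2^i$, the terms of $g(s)$ with index greater than $i$ vanish. Removing the floors from the other terms gives
$$g(s)\ge\frac{s}{K2^i}\,g(K2^i)=\frac{s\lambda^i}{K2^i}.\tag{11}$$

Thus $g\ge0$. Define $\psi(t)=\inf_{t'\ge t}g(t')$. This function is nondecreasing and subadditive, and $\psi(0)=0$.

**Lemma 8.** If $t=a2^j$ with integers $j\ge0$ and $0\le a\le2K$, then $\psi(t)=g(t)$.

*Proof.* Let $t'>t$. We must show that $g(t')\ge g(t)$. This is clear if $(t,t']$ contains no multiple of $K$.

Otherwise, let $i$ be the largest index such that $(t,t']$ contains a multiple of $K2^i$. Let $t^*$ be the smallest such multiple, and put $s=t^*-t\le K2^i$. The floors with index greater than $i$ are constant on $[t,t']$. Consequently the sum $t^*+(t'-t^*)$ has no carries, and the sum $t+s$ has none above $i$. By (10),
$$g(t')\ge g(t^*)\ge g(t)+g(s)-B_i.$$

We claim that $s\ge2^{i-1}$. If $i\le j+1$, then $s$ is a positive multiple of $2^{\min(i,j)}$. If $i\ge j+2$, then $t\le K2^{i-1}$ and $t^*\ge K2^i$. This proves the claim. By (11) and (9),
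$$g(s)\ge\frac{\lambda^i}{2K}=2\varepsilon\lambda^i\ge B_i.\qquad∎$$

### 4.2 A metric on a cycle

Let $m$ be the power of two with $3K\le m<6K$, and put
$$T=\lceil16K\ln K\rceil,\qquad N=m2^T,\qquad Z=\mathbb Z/N\mathbb Z.$$
Write $\|x-y\|$ for the cyclic distance on $Z$. The function $\phi(t)=\psi(t)+t/N$ is strictly increasing and subadditive, so
$$d_0(x,y)=\phi(\|x-y\|)$$
is a metric on $Z$. Its nonzero distances are at least $1/N$. Since $N/2<3K2^T$, its diameter is at most $3\lambda^T+1/2$, and hence at most
$$\Delta:=4\lambda^T.$$
Let $\partial_0$ denote excess with respect to $d_0$.

Let $G_j\subset Z$ be the set of multiples of $2^j$. For $0\le j\le T$, let $\Sigma_j$ be the graph on $G_j$ with edges $\{t,t+K2^j\}$. Since $K$ is odd and $N$ is a power of two, $\Sigma_j$ is a single cycle, which winds $K$ times around $Z$.

For $j<T$, each $x\in G_j\setminus G_{j+1}$ is the midpoint of exactly one edge $\{x-K2^j,x+K2^j\}$ of $\Sigma_{j+1}$. Subdividing all edges of $\Sigma_{j+1}$ at their midpoints produces $\Sigma_j$. The next lemma shows that the heuristic strictly prefers these subdivisions.

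**Lemma 9.** Let $0\le j\le T$ and $x,u,v\in G_j$, with $x\notin\{u,v\}$. Suppose that $\ell=\|u-v\|$ belongs to $\{0,K2^j,K2^{j+1}\}$ and that $\ell\le K2^T$. If $\ell=K2^{j+1}$ and $x$ is the midpoint of the shorter arc from $u$ to $v$, then
$$\partial_0(u,x,v)=\varepsilon\lambda^j.$$
In every other case, $\partial_0(u,x,v)>\varepsilon\lambda^j$.

*Proof.* Suppose first that $x$ is not on the shorter arc; this includes the case $\ell=0$. Since $\ell\le N/3$, one of $\|x-u\|$ and $\|x-v\|$ is at least $\ell$. The other is at least $2^j$. Lemma 8 and (11) give
$$\partial_0(u,x,v)\ge\phi(2^j)\ge\lambda^j/K>\varepsilon\lambda^j.$$

Now suppose that $x$ is on the shorter arc, with $\|x-u\|=a2^j$ and $0<a<2K$. The linear part of $\phi$ cancels, and Lemma 8 gives
$$\partial_0(u,x,v)=g(a2^j)+g(\ell-a2^j)-g(\ell).$$
If $a=K$, we are in the midpoint case, and the value is $2\lambda^j-\lambda^{j+1}=\varepsilon\lambda^j$.

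If $a\ne K$, then $K$ does not divide $a2^j$, because $K$ is odd. For every $i\le j$, the number $K2^i$ therefore divides $\ell$ but not $a2^j$. So the sum $a2^j+(\ell-a2^j)$ carries at every $i\le j$. By (10) and (9), the excess is at least $B_j>\varepsilon\lambda^j$. ∎

### 4.3 Creating the first winding tour

Add to $Z$ a *root* $o$ and *terminals* $z_0,\dots,z_m$, and call the resulting set $W$. Each $y\ne o$ has a *foot* $\bar y\in Z$, defined by
$$\bar y=y\quad(y\in Z),\qquad \bar z_{2i}=-iK2^T,\qquad\bar z_{2i-1}=iK2^T.$$
Put $M=2(m+3)\Delta$. For distinct $y,y'\ne o$ define
$$d(y,y')=d_0(\bar y,\bar y')+M\cdot\#\{\text{terminals among }y,y'\}.$$
This is a metric on $W\setminus\{o\}$: each terminal is attached to its foot by a pendant edge of length $M$. Finally, set
$$d(o,z_i)=2M-2(i+2)\Delta,\qquad d(o,0)=M,\qquad d(o,y)=M-\frac1N\quad(y\in Z\setminus\{0\}).$$
Note that $M+2\Delta\le d(o,z_i)\le2M-4\Delta$. The following bounds verify the triangle inequalities involving $o$.

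| Pair $y,y'$ | Difference of distances to $o$ | $d(y,y')$ | Sum of distances to $o$ |
|---|---|---|---|
| both in $Z$ | at most $1/N$ | in $[1/N,\Delta]$ | at least $M$ |
| one terminal | at most $M$ | in $[M,M+\Delta]$ | at least $2M$ |
| two terminals | at most $M$ | in $[2M,2M+\Delta]$ | at least $2M+4\Delta$ |

**Lemma 10.** Every run on $W$ that starts at $o$ has length at least $N$. Moreover, $\mathrm{OPT}(W)\le265N/K$.

*Proof.* We follow the run.

*The terminals.* As long as no point of $Z$ has been inserted, an uninserted terminal $z_i$ is at distance $d(o,z_i)>M$ from the inserted cities. Every point of $Z$ is within distance $M$ of $o$. So the run first selects $z_0,z_1,\dots,z_m$, in this order.

After $z_1$, the tour is the triangle $o,z_0,z_1$. Suppose inductively that $i\ge2$ and that the neighbors of $o$ are $z_{i-2}$ and $z_{i-1}$. Inserting $z_i$ costs

* at most $2M-3\Delta$ in the edge $oz_{i-2}$;
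* at least $2M-2\Delta$ in the edge $oz_{i-1}$;
* at least $2M$ in an edge between terminals.

So $z_i$ goes into $oz_{i-2}$, and the induction continues. The resulting tour is
$$o,\ z_m,\ z_{m-2},\ \dots,\ z_2,\ z_0,\ z_1,\ z_3,\ \dots,\ z_{m-1}.$$
Define the *projection* of an edge $yy'$ not containing $o$ to be $\bar y\bar y'$. The projections of the $m$ edges between terminals are exactly the edges of $\Sigma_T$.

*The order on $Z$.* The next city is $0$, which is the only one at distance $M$ from the inserted cities. From then on, the nearest inserted city to any point of $Z$ lies in $Z$.

Suppose that the inserted points of $Z$ form a set $P$ with $G_{j+1}\subseteq P\subsetneq G_j$. The points of $G_j\setminus P$ are at cyclic distance $2^j$ from $P$, and all other points are closer. Since $\phi$ is strictly increasing, the next city belongs to $G_j$. Thus the sets $G_j$ are completed in order of decreasing $j$.

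*The insertions from $Z$.* Inserting $x\in Z$ into an edge $yy'$ not containing $o$ costs $\partial_0(\bar y,x,\bar y')\le2\Delta$. Inserting it into an edge $oz_i$ costs at least $4\Delta-1/N>2\Delta$. So the two edges at $o$ are never used again.

Each $x\in G_T$ is the foot of a terminal. It can be inserted at cost zero into any edge whose projection has $x$ as an endpoint. By Lemma 9, every other edge has positive cost. Its insertion therefore adds a loop to the projected edges and changes nothing else. When $G_T$ is complete, the projected edges are those of $\Sigma_T$, together with loops.

Suppose that, when $G_{j+1}$ is complete, the projected edges are those of $\Sigma_{j+1}$ together with loops. By Lemma 9 and induction, each $x\in G_j\setminus G_{j+1}$ goes into the edge whose projection is $\{x-K2^j,x+K2^j\}$. That edge is still present, since each previous city of this stage subdivided its own edge. So when $G_j$ is complete, the projected edges are those of $\Sigma_j$ together with loops.

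At the end, the projection contains $\Sigma_0$. The tour therefore has length at least $N\phi(K)\ge N$.

*The optimum.* Visiting $Z$ in its natural cyclic order costs
$$N\phi(1)=\frac{(1+2\varepsilon)N}{K}+1\le\frac{3N}{K}.$$
Each of the other $m+2$ cities is within distance $M$ of $Z$, so it can be added at cost at most $2M$. By the choice of $T$,
$$\lambda^T=2^T\left(1-\frac1{8K}\right)^T\le\frac{2^T}{K^2}.$$
Since $m+3\le7K$ and $2^T\le N/(3K)$, the added cost is at most
$$2M(m+2)=16(m+2)(m+3)\lambda^T\le784\cdot2^T\le\frac{262N}{K}.\qquad∎$$

### 4.4 Removing the choice of the first city

Let $D=\operatorname{diam}W$. Let $V$ consist of two isometric copies $W^1,W^2$ of $W$ and two further cities $p,q$. For $y,y'\in W$ and $i\in\{1,2\}$, set
$$d(p,q)=20D,\qquad d(p,y^i)=d(q,y^i)=10D+d(o,y),$$
$$d(y^1,y'^2)=5D+\frac{\mathbf 1_{y=o}+\mathbf 1_{y'=o}}{N}.$$
This is a metric, because the nonzero distances in $W$ lie in $[1/N,D]$. A tour that visits $p$, $W^1$, $q$ and $W^2$ in turn shows that
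$$\mathrm{OPT}(V)\le2\,\mathrm{OPT}(W)+44D\le24\,\mathrm{OPT}(W).\tag{12}$$

Consider any run on $V$. Its first three cities are, in some order, $p$, $q$ and a city in one of the copies. By symmetry, assume that this copy is $W^1$. The fourth city is then $o^2$. It is inserted into $pq$ at cost zero, since each of the other two edges costs at least $4D$.

From now on, the tour consists of a $p$–$q$ path through cities of $W^1$ and a $p$–$q$ path through cities of $W^2$. Indeed, each new city can be inserted into its own path at cost at most $2D$, while every edge of the other path costs at least $4D$. The nearest inserted city to a city of $W^2$ lies in $W^2$. So the cities of $W^2$ are selected in a farthest-first order of $W$ starting at $o$.

For insertions from $W^2$, an edge $py^2$ or $qy^2$ has the same costs as $o^2y^2$. The path $p,o^2,q$ therefore behaves as two loops at the root. The terminal $z_0$ enters one of them.

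Inserting a later city $x$ into the other loop would cost $2d(o,x)$. This exceeds $2M$ for a terminal and exceeds $2\Delta$ for a point of $Z$. In the run of Lemma 10, the terminals after $z_0$ cost less than $2M$, and the points of $Z$ cost at most $2\Delta$. So the second loop is never used, and the insertions in $W^2$ proceed as in Lemma 10.

The output therefore has length at least $N$. By Lemma 10 and (12), every run on $V$ has ratio at least $K/6360$.

Finally, $|V|=2(N+m+2)+2=\exp(O(K\log K))$. For every large $n$, we can thus choose an odd $K=\Omega(\log n/\log\log n)$ with $|V|\le n$. Theorem 2 is proved. ∎

Every finite metric space embeds isometrically in $\ell_\infty$. Hence Theorem 2 also shows that Theorem 1 does not extend to all Banach spaces.
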